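\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\C}{{\mathbb C}}
\newcommand{\calo}{{\cal O}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\codim}{\operatorname{codim}}
\def\qed{\rule{2.3mm}{2.3mm}}

\begin{document}

\title{\bf On the singular set of Dirac manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the singular set of a holomorphic Dirac or Poisson structure cannot be small. If the generic leaves have codimension $q\neq 1$, then every irreducible component of the set of non-regular points has codimension at most $q+1$. For $q=1$ the bound is $3$. These bounds are sharp, and they hold for formal Poisson structures as well. Thus, outside corank one, the dimension predicted by Bondal and Beauville for the first degeneracy locus of a compact Poisson manifold is forced locally. As a consequence, we determine all isolated singular leaves: they have codimension three, and their transverse Poisson structure is the Jacobian structure of a function. For smooth Dirac manifolds, the same is true at the level of Taylor series whenever the singularity is algebraically isolated.
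\end{abstract}

\section{Introduction}

A {\em Dirac structure} on a manifold $M$ is a Lagrangian subbundle $L\subset TM\oplus T^*M$ which is involutive for the Courant bracket \cite{C90}. Closed 2-forms, foliations and Poisson structures are the basic examples. A Dirac structure decomposes $M$ into pre-symplectic leaves. A point is {\em regular} if the dimension of the leaves is constant around it, and the other points form the {\em singular set}.

\medskip
Dufour and Wade \cite{DW08}, extending work of Weinstein \cite{We83}, studied Dirac structures near non-regular points. They attached a transverse Poisson structure to each leaf, and they showed that the dimension of the leaves can only jump by even numbers. One would also like to know along which sets it can jump. In particular, the simplest singularities should be those where a single leaf is singular, and one would like to have the list of them. The purpose of this paper is to give a sharp bound for the size of the singular set in the holomorphic and formal categories, and to deduce this list.

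Suppose that $L$ is holomorphic and that its generic leaves have codimension $q$. The theory of skew-symmetric matrices bounds the codimension of a non-empty singular set by $(q+1)(q+2)/2$. We show in Section 4 that every irreducible component $\Sigma_0$ of the singular set satisfies
$$\codim \Sigma_0\leq q+1 \qquad \mbox{if } q\neq 1.$$
For a Poisson structure of generic rank $2r$, this reads $\dim\Sigma_0\geq 2r-1$.

The number $2r-1$ is familiar from global Poisson geometry. Bondal \cite{Bo93} conjectured that, on a Fano manifold of dimension greater than $2j$, the locus where a Poisson structure has rank at most $2j$ has a component of dimension at least $2j+1$. Polishchuk \cite{Po97} proved this for the first degeneracy locus, that is, for $j=r-1$, and further cases are due to Gualtieri and Pym \cite{GP13} and to Druel, Pereira, Pym and Touzet \cite{DPPT26}. Beauville \cite{Be11} weakened Polishchuk's hypothesis to the non-vanishing of a power of the first Chern class. He also proposed a conjecture which implies that, on any compact manifold, a non-empty first degeneracy locus has a component of dimension at least $2r-1$ (see \cite[\S 7]{Dr17}). The argument of Polishchuk and Beauville rests on Bott's vanishing theorem, and it produces one large component. Our theorem gives the bound, for $q\neq1$, on every component and without any compactness or positivity. It does not address the lower degeneracy loci, for which the corresponding local statement is false.

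\medskip
In Section 5, we show that an isolated singular leaf always has codimension three, and that its transverse Poisson structure is
$$\{x_1,x_2\}={\partial f\over\partial x_3},\qquad \{x_2,x_3\}={\partial f\over\partial x_1},\qquad \{x_3,x_1\}={\partial f\over\partial x_2} \leqno(1)$$
for a function $f$ with an isolated critical point. Since we work with formal power series, this also applies to the Taylor series of smooth structures.

\medskip
The tool for these results is a formal Frobenius theorem with singularities, which we prove in Section 3. Its model is the work of Malgrange \cite{Ma76,Ma77}. Malgrange assumes that the foliation is defined by exactly $q$ one-forms, whereas this is what we need to prove. We use the formal graph of a foliation, as in Bogomolov and McQuillan \cite{BM16} and Bost \cite{Bos01}, together with a finiteness argument in the spirit of Faltings \cite{Fa79}. The last step, in Section 4, is close to Beauville's observation that a symplectic singularity which is a complete intersection is singular in codimension at most three \cite{Be00}.

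\medskip
Section 2 collects the definitions and the known facts that we use. The main results are Theorems \ref{formal bound}, \ref{main} and \ref{isolated}.

\section{Preliminaries}

\subsection{Dirac structures}

Let $M$ be a smooth or complex manifold. In the complex case, all bundles and sections are holomorphic. A Dirac structure is a subbundle $L\subset TM\oplus T^*M$ of rank $\dim M$ on which the quadratic form $(X,\alpha)\mapsto\alpha(X)$ vanishes, and whose local sections are stable under
$$[(X,\alpha),(Y,\beta)]=([X,Y],\ {\cal L}_X\beta-i_Yd\alpha).$$
The projection of $L$ to $TM$ is the tangent distribution of the leaves. If $L$ is the graph of a Poisson tensor, these are the symplectic leaves.

\begin{prop}{\rm (\cite[Sections 3 and 4]{DW08})}
\label{transverse}
Let $P$ be the leaf through a point $m$, and let $Q$ be a small submanifold through $m$ with $T_mM=T_mP\oplus T_mQ$. Then $L$ induces a Poisson structure $\Pi_Q$ on $Q$ which vanishes at $m$, and whose germ depends only on $P$ up to isomorphism. Moreover, the germ of $M$ at $m$ can be identified with that of $P\times Q$ in such a way that the codimension of the leaf through $(u,z)$ is the corank of $\Pi_Q$ at $z$.
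\end{prop}

Indeed, in the normal form of \cite{DW08}, the leaves are spanned by vector fields $X_i$ lifting $\partial/\partial u_i$ and by the image of a bivector field $\Pi^V$ which is tangent to the slices $u=$ constant. One has $\Pi^V|_Q=\Pi_Q$ and $[X_i,\Pi^V]=0$, so the identification is obtained by composing the flows of the $X_i$. The construction uses only linear algebra and flows. Hence it is equally valid for complex manifolds.

\medskip
Suppose that $M$ is complex and connected. The {\em corank} $q$ of $L$ is the smallest codimension of a leaf. The singular set $\Sigma(L)$ is the union of the leaves of codimension greater than $q$. It is a proper analytic subset of $M$.

\subsection{Formal Poisson structures}

Let $k$ be a field of characteristic zero and let $R=k[[x_1,\dots,x_n]]$. Formal multivector fields and differential forms have their coefficients in $R$. We regard them as sections of trivial bundles on $\Spec R$, and we write $\Omega^j$ for the bundle of $j$-forms. For such a tensor $T$, we denote by $V(T)\subset\Spec R$ the closed set defined by its coefficients. The dimension of $V(T)$ can be read from the Hilbert--Samuel function. Therefore it does not change when $k$ is enlarged and, if $k=\C$ and $T$ converges, it is the dimension of the germ of the zero set of $T$.

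A {\em formal Poisson structure} is a formal bivector field $\Pi$ with $[\Pi,\Pi]=0$. Let $r$ be the largest integer such that $\Pi^r=\Pi\wedge\dots\wedge\Pi$ is not zero. We call $q=n-2r$ the {\em corank} of $\Pi$, and $\Sigma(\Pi)=V(\Pi^r)$ its {\em singular set}.

\medskip
We will use the following standard facts (see \cite{AM69,Ha67,Mat86}).

\smallskip
\noindent{\bf (i)} If $U$ is the complement in $\Spec R$ of a closed set of codimension $c\geq2$, then $H^0(U,\calo)=R$ and $H^i(U,\calo)=0$ for $1\leq i\leq c-2$.

\smallskip
\noindent{\bf (ii)} On the spectrum of a normal Noetherian domain, a rational function which is regular outside a closed set of codimension at least two is regular.

\smallskip
\noindent{\bf (iii)} A domain of finite type over a complete Noetherian local ring is catenary. Its normalization is finite over it, and a prime of the normalization has the same height as its contraction.

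\smallskip
\noindent{\bf (iv)} Let $A$ be a ring which is complete for the powers of an ideal ${\mathfrak a}$, and let $B$ be an $A$-module with a separated filtration $B=B^0\supset B^1\supset\cdots$ such that ${\mathfrak a}B^m\subset B^{m+1}$. If ${\rm gr}\,B$ is finitely generated over ${\rm gr}\,A$, then $B$ is finitely generated over $A$ \cite[Proposition 10.24]{AM69}.

\section{Formal first integrals}

Let $\Theta$ be a non-zero formal $q$-form, with $q\geq1$. We set
$$p=n-q,\qquad \Sigma=V(\Theta),\qquad U=\Spec R\setminus\Sigma.$$
We say that $\Theta$ {\em defines a foliation} if, over $U$, its kernel $F=\{\xi\mid i_\xi\Theta=0\}$ is a subbundle of rank $p$ whose sections are closed under the Lie bracket.

\begin{thm}
\label{frobenius}
Suppose that $\Theta$ defines a foliation, and that $\Sigma$ is non-empty of dimension $d\leq p-2$. Then there are a field $K\supset k$ and series $f_1,\dots,f_q,g\in K[[x_1,\dots,x_n]]$ such that
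$$df_1\wedge\dots\wedge df_q=g\,\Theta\qquad\mbox{and}\qquad g(0)\neq0.$$
\end{thm}

The idea is the following. We consider the space of pairs $(x,y)$ of infinitely near points of a leaf. The bound on $d$ forces this space to extend far enough to contain a pair with $x$ regular and $y=0$. We then carry the first integrals from $x$ to $y$. We first set up some notation, and then prove four lemmas.

\medskip
Write $\Theta=\sum\theta_J\,dx_J$, where $J$ runs over those $q$-element subsets of $\{1,\dots,n\}$ for which $\theta_J\neq0$. Put $R_J=R[1/\theta_J]$ and let $\kappa$ be the fraction field of $R$. The open sets $\Spec R_J$ cover $U$. Over $\Spec R_J$, the bundle $F$ has a unique basis of the form
$$\xi_i={\partial\over\partial x_i}+\sum_{j\in J}a_{ij}{\partial\over\partial x_j},\qquad i\notin J,\quad a_{ij}\in R_J.$$
These vector fields commute, because their brackets lie in $F$ and involve only the $\partial/\partial x_j$ with $j\in J$.

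Let $v=(v_1,\dots,v_n)$ be new variables. The Taylor expansion
$$a\longmapsto a(x+v)=\sum_\alpha{\partial^\alpha a\over\alpha!}\,v^\alpha$$
is a ring homomorphism $R_J\to R_J[[v]]$ which turns $\partial/\partial x_i$ into $\partial/\partial v_i$. Hence the $R_J$-linear derivations
$$\xi_i^v={\partial\over\partial v_i}+\sum_{j\in J}a_{ij}(x+v){\partial\over\partial v_j},\qquad i\notin J,$$
commute. By the usual formal Frobenius theorem, applied over the ${\mathbb Q}$-algebra $R_J$, there is for each $j\in J$ a unique series $\Phi^J_j\in R_J[[v]]$ which is killed by all the $\xi_i^v$ and which reduces to $v_j$ when $v_i=0$ for all $i\notin J$. We write $\Phi^J=(\Phi^J_j)_{j\in J}$. Together with the $v_i$, $i\notin J$, these series form a system of formal coordinates over $R_J$, in which $\xi^v_i=\partial/\partial v_i$. In particular, for two indices $I$ and $J$, we have
$$\Phi^J=\psi^{JI}(\Phi^I), \leqno(2)$$
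where $\psi^{JI}$ is a $q$-tuple of power series without constant term, with coefficients in $R[1/\theta_I\theta_J]$.

It follows from (2) that the ring $C=\kappa[[v]]/(\Phi^J)$ does not depend on $J$. It is a power series ring over $\kappa$ in the $p$ variables $v_i$, $i\notin J$. Let $C_J\subset C$ be the image of $R_J[[v]]$, which is the power series ring over $R_J$ in the same variables. Define
$$B=\bigcap_J C_J\ \subset\ C.$$
This is an algebra over
$$A=R[[v]]=k[[x,y]],\qquad\mbox{where } y=x+v.$$
An element $a\in R$ thus has two images in $B$. We denote them by $a$ and $a(y)$.

\begin{lemma}
\label{finite}
The ring $B$ is a finitely generated $A$-module. It is a complete Noetherian local domain, and it is normal.
\end{lemma}

\noindent{\it Proof:}
Consider the separated filtration $B^m=B\cap(v)^mC$. The linear part of $\Phi^J_j$ is $v_j-\sum_{i\notin J}a_{ij}v_i$. These linear forms are the equations of the total space $|F|\subset U\times{\mathbb A}^n$ of $F$ over $\Spec R_J$. So the leading term of an element of $C_J$ is a regular function on the part of $|F|$ which lies over $\Spec R_J$. This gives an inclusion of $R[v]$-modules
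$${\rm gr}\,B\ \subset\ H^0(|F|,\calo).$$

Let $W$ be the closure of $|F|$ in $\Spec R[v]$. It is integral, of codimension $q$. The set $W\setminus|F|$ is contained in $\Sigma\times{\mathbb A}^n$, whose codimension in $\Spec R[v]$ is $n-d\geq q+2$. By (iii), $W\setminus|F|$ has codimension at least two in $W$, and so does its preimage in the normalization $\widetilde W$. By (ii), every regular function on $|F|$ extends to $\widetilde W$. Since $\widetilde W$ is finite over $W$, we see that ${\rm gr}\,B$ is finitely generated over $R[v]={\rm gr}\,A$. By (iv), $B$ is finitely generated over $A$.

A domain which is finite over the complete local ring $A$ is Noetherian, local and complete. Finally, each $C_J$ is regular, hence normal, and an intersection of normal subrings of a domain is normal.
\hfill\qed

\begin{lemma}
\label{dimension}
{\rm a)} The elements $\theta_J(y)$ are not zero, and their common zero set has codimension at least two in $\Spec B$.

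{\rm b)} There are a prime ideal ${\mathfrak p}\subset B$ and an index $J$ such that $y_1,\dots,y_n\in{\mathfrak p}$ and $\theta_J\notin{\mathfrak p}$.
\end{lemma}

\noindent{\it Proof:}
Put ${\mathfrak b}=B^1$. Taking constant terms and using (i), we get $B/{\mathfrak b}=\bigcap_JR_J=R$. The image of $\theta_J(y)$ in this quotient is $\theta_J$, so $\theta_J(y)\neq0$.

The local ring $B_{\mathfrak b}\subset C$ contains $\kappa$ and the $v_i$, and its residue field is $\kappa$. Hence $B_{\mathfrak b}/{\mathfrak b}^mB_{\mathfrak b}$ maps onto $C/(v)^mC$, and its length is at least $\binom{m+p-1}{p}$. This shows that $\dim B_{\mathfrak b}\geq p$. Since $\dim B/{\mathfrak b}=n$, we obtain
$$\dim B\geq n+p.$$

The quotient of $B$ by all the $\theta_J(y)$ is finite over the corresponding quotient of $k[[x,y]]$, so its dimension is at most $n+d\leq\dim B-2$. As $B$ is a catenary local domain, this proves a).

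By Krull's theorem, $B/(y_1,\dots,y_n)$ has dimension at least $p$. Its quotient by all the $\theta_J$ is finite over the corresponding quotient of $R$, so it has dimension at most $d<p$. This proves b).
\hfill\qed

\medskip
From now on, we fix ${\mathfrak p}$ and $J$ as in Lemma \ref{dimension}, and we put $B_J=B[1/\theta_J]$. Let $w=(w_1,\dots,w_n)$ be a third set of variables. We denote by $\overline h$ the class in $C$ of a series $h\in\kappa[[v]]$, and we define
$$e:\kappa[[v]]\longrightarrow C[[w]],\qquad e(h)=\sum_\alpha{\overline{\partial_v^\alpha h}\over\alpha!}\,w^\alpha.$$
This is a ring homomorphism which turns $\partial/\partial v_i$ into $\partial/\partial w_i$. For $a\in R$, it sends $a(x+v)$ to
$$a(y+w)=\sum_\alpha{(\partial^\alpha a)(y)\over\alpha!}\,w^\alpha\ \in B[[w]].$$

\begin{lemma}
\label{poles}
For any $j\in J$, we have $e(\Phi^J_j)\in B_J[[w]]$.
\end{lemma}

\noindent{\it Proof:}
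Fix a multi-index $\alpha$ and an index $I$. By (2), we can write $\Phi^J_j=\sum_\beta\psi_\beta\,(\Phi^I)^\beta$ with $\psi_\beta\in R[1/\theta_I\theta_J]$. The operator $\partial_v^\alpha$ maps the ideal $(\Phi^I)^{|\alpha|+1}$ into the ideal $(\Phi^I)$. Therefore,
$$\overline{\partial_v^\alpha\Phi^J_j}=\sum_{|\beta|\leq|\alpha|}\psi_\beta\ \overline{\partial_v^\alpha\big((\Phi^I)^\beta\big)}.$$
This sum is finite, so its product with a sufficiently high power of $\theta_J$ lies in $C_I$. The same power can be used for all $I$, and the product then lies in $B$.
\hfill\qed

\begin{lemma}
\label{factor}
There is an invertible series $G\in B_J[[w]]$ such that
$$\bigwedge_{j\in J}d_w\,e(\Phi_j^J)=G\,\sum_I\theta_I(y+w)\,dw_I. \leqno(3)$$
\end{lemma}

\noindent{\it Proof:}
Put $\Theta^v=\sum_I\theta_I(x+v)\,dv_I$. The $q$-forms $\Theta^v$ and $\bigwedge_{j\in J}d_v\Phi^J_j$ are both annihilated by contraction with the $\xi_i^v$. Such a form is determined by its coefficient of $dv_J$. At $v=0$, these coefficients are $\theta_J$ and $1$, respectively. Hence,
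$$\bigwedge_{j\in J}d_v\Phi^J_j=\gamma_J\,\Theta^v,\qquad\mbox{with}\quad \gamma_J\in R_J[[v]],\quad \gamma_J|_{v=0}=1/\theta_J.$$
Applying $e$, we get (3) with $G=e(\gamma_J)\in C[[w]]$.

We show first that $G\in B_J[[w]]$. By (3) and Lemma \ref{poles}, we have $G\,\theta_I(y+w)\in B_J[[w]]$ for every $I$. The series $\theta_I(y+w)$ becomes invertible when $\theta_I(y)$ is inverted. So the coefficients of $G$ lie in $B_J[1/\theta_I(y)]$ for every $I$. By Lemma \ref{finite}, Lemma \ref{dimension} a) and (ii), they lie in $B_J$.

It remains to see that the constant term $\overline{\gamma_J}$ of $G$ is invertible in $B_J$. Define $\gamma_I\in R_I[[v]]$ in the same way for every $I$. By (2), we have $\gamma_J=(\det D\psi^{JI})(\Phi^I)\,\gamma_I$. Thus $\overline{\gamma_J}$ is a multiple of $\overline{\gamma_I}$ by an element of $\kappa$. Comparing the values at $v=0$, we find
$$\theta_J\,\overline{\gamma_J}=\theta_I\,\overline{\gamma_I}\ \in C_I\qquad\mbox{for all } I.$$
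So $\theta_J\overline{\gamma_J}$ belongs to the local ring $B$. It is congruent to $1$ modulo $B^1$, hence it is a unit.
\hfill\qed

\medskip
\noindent{\it Proof of Theorem \ref{frobenius}:}
Let $K$ be the fraction field of $B/{\mathfrak p}$. Since $\theta_J\notin{\mathfrak p}$, we have a homomorphism of $k$-algebras $\lambda:B_J\to K$. Since $y_1,\dots,y_n\in{\mathfrak p}$, we have $\lambda(a(y))=a(0)$ for all $a\in R$. Consequently, when applied to coefficients, $\lambda$ sends $a(y+w)$ to $a(w)$. Thanks to Lemmas \ref{poles} and \ref{factor}, we can apply $\lambda$ to (3). We obtain
$$\bigwedge_{j\in J}d\big(\lambda\, e(\Phi^J_j)\big)=\lambda(G)\sum_I\theta_I(w)\,dw_I,$$
where $\lambda(G)$ is invertible in $K[[w]]$. This is the required identity, written in the variables $w$.
\hfill\qed

\medskip
\noindent{\bf Remark.} When $q=1$, one can take $K=k$. It suffices to apply to the coefficients of the equation $df_1=g\Theta$ a $k$-linear map $K\to k$ which sends $g(0)$ to $1$.

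\section{The codimension of the singular set}

\begin{thm}
\label{formal bound}
Let $\Pi$ be a formal Poisson structure of corank $q$ whose singular set is not empty. Then either
$$\codim\Sigma(\Pi)\leq q+1,$$
or $q=1$ and $\codim\Sigma(\Pi)=3$.
\end{thm}

\noindent{\it Proof:}
Put $\Sigma=\Sigma(\Pi)$ and $c=\codim\Sigma$. If $q=0$, then $\Pi^r$ has a single coefficient and $c=1$. So we assume that $q\geq1$ and $c\geq q+2$, and we have to prove that $c\leq3$.

Consider the $q$-form
$$\Theta=i_{\Pi^r}(dx_1\wedge\dots\wedge dx_n),$$
for which $V(\Theta)=\Sigma$. Over $U=\Spec R\setminus\Sigma$, the image of $\Pi$ is a subbundle $F$ of rank $p=2r$. It is involutive, because it is spanned by the Hamiltonian vector fields. The tensor $\Pi$ is a nondegenerate section of $\Lambda^2F$, so $\Pi^r$ generates $\Lambda^pF$ and $F$ is the kernel of $\Theta$. Thus $\Theta$ defines a foliation, and $\dim\Sigma=n-c\leq p-2$.

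By Theorem \ref{frobenius}, after enlarging $k$, we can write $df_1\wedge\dots\wedge df_q=g\Theta$ with $g$ invertible. The forms $df_1,\dots,df_q$ are then independent at each point of $U$, and their common kernel is $F$. Hence {\em the annihilator $F^\circ\subset\Omega^1$ of $F$ is a trivial bundle over $U$}.

Now suppose that $c\geq4$. Let $E$ be the bundle of 2-forms on $U$ whose restriction to $F$ is zero. We have two exact sequences
$$0\to E\to\Omega^2\to\Lambda^2F^*\to0,\qquad 0\to S^2F^\circ\to F^\circ\otimes\Omega^1\stackrel{\wedge}{\longrightarrow}E\to0.$$
The bundles $S^2F^\circ$ and $F^\circ\otimes\Omega^1$ are trivial, and $H^1(U,\calo)=H^2(U,\calo)=0$ by (i). So the second sequence gives $H^1(U,E)=0$. By the first sequence, the leafwise symplectic form $\omega\in H^0(U,\Lambda^2F^*)$ is the restriction to $F$ of a 2-form $\eta$ on $U$. By (i) again, the coefficients of $\eta$ lie in $R$.

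Consider the function $h=\langle\eta^r,\Pi^r\rangle\in R$. It vanishes on $\Sigma$, so it is not a unit, and its zero set has codimension at most one. On the other hand, over $U$ we have $h=\langle\omega^r,\Pi^r\rangle$, which vanishes nowhere. This contradicts $c\geq4$.
\hfill\qed

\begin{thm}
\label{main}
Let $L$ be a holomorphic Dirac structure of corank $q$ on a connected complex manifold. Then every irreducible component of $\Sigma(L)$ has codimension at most $q+1$ if $q\neq1$, and at most $3$ if $q=1$.
\end{thm}

\noindent{\it Proof:}
Let $\Sigma_0$ be a component, and choose a point $m\in\Sigma_0$ which lies on no other component. By Proposition \ref{transverse}, the transverse Poisson structure $\Pi_Q$ at $m$ has corank $q$, and the germ of its singular set has the same codimension as $\Sigma_0$. The same is true of its Taylor series, to which we apply Theorem \ref{formal bound}.
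\hfill\qed

\begin{cor}
\label{bondal}
Let $\Pi$ be a holomorphic Poisson structure of generic rank $2r$ on a connected complex manifold of dimension different from $2r+1$. Then every irreducible component of the locus where $\Pi$ has rank less than $2r$ has dimension at least $2r-1$.
\end{cor}

\noindent{\it Proof:} Apply Theorem \ref{main} to the graph of $\Pi$. \hfill\qed

\medskip
The theorem also controls the jumps of type of a generalized complex structure \cite{G11}. By Bailey's theorem \cite{Ba13}, such a structure is locally equivalent to the product of a real symplectic manifold $S$ and a holomorphic Poisson manifold $N$. In this model, the type at a point is the complex corank of the Poisson tensor of $N$ at that point. Theorem \ref{main} therefore gives:

\begin{cor}
Let $M$ be a connected generalized complex manifold of generic type $q\neq1$. In each local model $S\times N$, the locus where the type exceeds $q$ is $S\times Z$, where every irreducible component of the analytic set $Z$ has complex codimension at most $q+1$.
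\end{cor}

\noindent{\bf Examples}

\noindent{\bf a)} On $\C\times\C^{q+1}$, the Poisson structure
$${\partial\over\partial t}\wedge\sum_{i=0}^qz_i{\partial\over\partial z_i}$$
has corank $q$, and its singular set $\{z=0\}$ has codimension $q+1$. If $f$ has an isolated critical point, then the structure (1) has corank one and its singular set has codimension three. Taking products with symplectic vector spaces, we see that Theorem \ref{main} is sharp for every corank and every positive rank.

\medskip
\noindent{\bf b)} Integrability is essential. Consider the bivector field on $\C^4$ with components
$$\Pi_{12}=z_1^2,\quad \Pi_{34}=z_2^2,\quad \Pi_{13}=z_3^2,\quad \Pi_{24}=z_4^2,$$
$$\Pi_{14}=z_3z_4-z_1z_2,\quad \Pi_{23}=z_3z_4+z_1z_2$$
(compare with \cite{CL19}). Its Pfaffian $\Pi_{12}\Pi_{34}-\Pi_{13}\Pi_{24}+\Pi_{14}\Pi_{23}$ is zero, so it has corank two. However, it vanishes only at the origin, which has codimension four.

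\medskip
\noindent{\bf c)} Corollary \ref{bondal} does not extend to the lower degeneracy loci. For the linear Poisson structure on ${\mathfrak{sl}}_3(\C)^*$, the locus where the rank is at most two is a single point.

\section{Isolated singular leaves}

We say that a formal Poisson structure $\Pi$ has an {\em isolated singularity} if $\Sigma(\Pi)$ is the closed point of $\Spec R$. Equivalently, the coefficients of $\Pi^r$ generate a proper ideal of finite codimension in $R$. The structure (1) has this property whenever the partial derivatives of $f$ generate such an ideal, that is, whenever $f$ has an (algebraically) isolated critical point. There are no other examples:

\begin{thm}
\label{isolated}
Let $\Pi$ be a formal Poisson structure in $n$ variables with an isolated singularity. Then $n=3$ and, in suitable formal coordinates, $\Pi$ is given by {\rm (1)} for a series $f$ with an isolated critical point. If $k=\C$ and $\Pi$ converges, then $f$ and the coordinates can be chosen holomorphic.
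\end{thm}

\noindent{\it Proof:}
Since $\Sigma(\Pi)$ is not empty, we have $r\geq1$. So
$$\codim\Sigma(\Pi)=n=q+2r\geq q+2,$$
and Theorem \ref{formal bound} gives $q=1$ and $n=3$. Put $\Theta=i_\Pi(dx_1\wedge dx_2\wedge dx_3)$. By Theorem \ref{frobenius} and the remark which follows its proof, there are $f,g\in R$ such that $df=g\Theta$ and $g(0)\neq0$. In the convergent case, $f$ and $g$ can be chosen holomorphic. Indeed, by Malgrange's theorem \cite{Ma76}, a germ of integrable holomorphic 1-form whose zero set has codimension at least three is the product of a unit and an exact form.

Replace $x_1$ by $x_1'=\int_0^{x_1}g\,dx_1$. We get
$$df=i_\Pi(dx_1'\wedge dx_2\wedge dx_3),$$
which is (1). The coefficients of $\Pi$ are now the partial derivatives of $f$, so the critical point of $f$ is isolated.
\hfill\qed

\medskip
Let $P$ be a leaf of a smooth or holomorphic Dirac structure $L$. We call $P$ an {\em algebraically isolated singular leaf} if the Taylor series of its transverse Poisson structure has an isolated singularity. By Proposition \ref{transverse}, this does not depend on the transversal. In the holomorphic case, it simply means that, near one of its points, the local leaf coincides with $\Sigma(L)$.

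\begin{cor}
An algebraically isolated singular leaf $P$ of a smooth or holomorphic Dirac manifold has codimension three. Near any point of $P$, all the other local leaves have codimension one. The transverse Poisson structure is isomorphic to a structure {\rm (1)} in the holomorphic case, and its Taylor series is isomorphic to such a structure in the smooth case.
\end{cor}

\noindent{\it Proof:}
The first and last assertions follow from Theorem \ref{isolated}. By Nakayama's lemma, the coefficients of $\Pi_Q$ generate an ideal of germs which contains a power of the maximal ideal. So $\Pi_Q$ does not vanish on a punctured neighborhood of the origin in the three-dimensional manifold $Q$, and it has corank one there. We conclude with Proposition \ref{transverse}.
\hfill\qed

\medskip
\noindent{\bf Remark.} Over the real numbers, it is not enough to assume that the singular leaf is isolated as a set. The inversion $x\mapsto x/|x|^2$ of ${\mathbb R}^{2r}$ transforms $\partial/\partial x_i$ into $|x|^2\partial/\partial x_i-2x_i\sum_jx_j\partial/\partial x_j$. Hence it transforms the constant symplectic Poisson tensor into a polynomial one, which is nondegenerate at every real point except the origin. In agreement with Theorem \ref{main}, its complex singular set is the hypersurface $\sum_jx_j^2=0$.

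\end{document}
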